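\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\calD}{\mathcal D}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\Mci}{\mathcal M_g^{\textup{ci}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\divi}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmnostar}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem*{rmknostar}{Remark}
\newtheorem*{conven}{Conventions and notations}

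\begin{document}

\title{On nondegeneracy of curves in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the curves that can be cut out in an algebraic torus by a nondegenerate system of Laurent polynomials, with no restriction on the number of variables or on the Newton polytopes. We prove that such a curve of genus $g$ has gonality $o(g)$. We then show that the locus $\Mci$ of these curves satisfies $2g+3\le\dim\Mci\le 2g+c$ for $g\ge6$, where $c$ is an absolute constant. Thus all tori together provide only boundedly many moduli beyond the $2g+1$ that Castryck and Voight found in two variables.
\end{abstract}

\maketitle

Let $f_1,\dots,f_r\in\CC[x_1^{\pm1},\dots,x_n^{\pm1}]$ have Newton polytopes $\Delta_1,\dots,\Delta_r$, of arbitrary dimensions. For a linear form $\rho$ on $\Z^n$, let $f_i^\rho$ consist of the terms of $f_i$ whose exponents minimize $\rho$. Following Khovanski\u\i\ \cite{Kh1}, the system is \emph{nondegenerate} if for every $\rho$, including $\rho=0$, the differentials $df_i^\rho$ are linearly independent at each solution of
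\[ f_1^\rho=\dots=f_r^\rho=0 \]
in $\CC^{*n}$. A system with general coefficients is nondegenerate. We call a smooth projective curve a \emph{nondegenerate complete intersection} if, for some $n$, it is birational to a component of the zero set of such a system with $r=n-1$.

These are the curves whose invariants can be read off from polytopes. For $n=2$ they are the input of the point counting algorithm of Castryck--Denef--Vercauteren \cite{CDV}, and this led Castryck and Voight \cite{CV} to count them. They found $2g+1$ moduli for $g\ge4$, $g\neq7$, out of the $3g-3$ moduli of $\calM_g$. Curves with $n=2$ are also special in that their gonality is $O(\sqrt g)$; see Castryck--Cools \cite{CC} and Smith \cite{Smith}.

More variables give much more freedom. One obtains complete intersections in scrolls, in weighted projective spaces and in products of projective spaces, as well as determinantal curves given by matrices of any size. One can also name a polynomial by a new variable, use that variable in further equations, and repeat this indefinitely. So we ask: \emph{How much of $\calM_g$ can be reached by adding variables?} Since $\calM_g$ is of general type for large $g$ (see \cite{HM}), one cannot reach all of it. We know of no sharper bound in the literature that is uniform in $n$. The difficulty is that $n$ is not bounded in terms of $g$, while the usual finiteness theorems on lattice polytopes depend on the dimension.

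Our answer has two parts. The first is proved in Section~\ref{secgon}.

\begin{thmnostar}
For every $\eta>0$ there is a $g_0$ such that every nondegenerate complete intersection curve of genus $g\ge g_0$ has gonality at most $\eta g$. In particular, such a curve can be Brill--Noether general in only finitely many genera.
\end{thmnostar}

The second is proved in Sections~\ref{secupper}--\ref{seclower}. Let $\Mci\subset\calM_g$ be the locus of nondegenerate complete intersections. It is a countable union of constructible sets, and $\dim\Mci$ denotes the largest of their dimensions.

\begin{thmnostar}
There is an absolute constant $c$ such that
\[ 2g+3\le\dim\Mci\le 2g+c\qquad\text{for all }g\ge6. \]
Moreover, the curves in any irreducible family of nondegenerate complete intersections with at least $2g$ moduli have gonality bounded by an absolute constant.
\end{thmnostar}

\begin{rmknostar}
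The upper bounds hold in every characteristic (Remark~\ref{charp}). The gonality can be of order $g/\log g$ (Example~\ref{quadrics}). We do not compute $c$, and we do not decide whether $\dim\Mci=2g+3$ for large $g$.
\end{rmknostar}

Both results rest on Theorem~\ref{main}, a statement on mixed volumes whose constants do not depend on the ambient dimension. Its proof occupies Sections~\ref{secmodels}--\ref{secshrink}. We shrink polytopes by moving their facets inwards, as in Haase--Schicho \cite{HS} and Di Rocco--Haase--Nill--Paffenholz \cite{DHNP}, until a fibration appears. The toric fibers may have any dimension, but the equations cut out subvarieties of bounded dimension in them, and to these we apply Birkar's theorems on Fano varieties \cite{B1,B2}.

\begin{conven}
We work over $\CC$. We write $M$ for a lattice of rank $n$, $N$ for its dual, and $\T_M$ for the torus with character group $M$. A \emph{lattice segment} is $[0,m]$ with $m\in M\setminus\{0\}$. For compact convex $G\subset M_\R$ put $h_G(\rho)=-\min_{u\in G}\langle u,\rho\rangle$. We write $G\preceq G'$ if a translate of $G$ lies in $G'$. The product $G_1\cdots G_n$ denotes the mixed volume, normalized so that $G^n$ is $n!$ times the volume. We put $\Delta_I=\sum_{i\in I}\Delta_i$. Rays of fans are identified with their primitive generators. For singularities of pairs we follow \cite{Kollar}; the prefix ``sub'' allows negative coefficients.
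\end{conven}

\section{Nondegenerate systems}\label{secsystems}

Our reference for toric varieties is \cite{CLS}. A smooth projective toric variety $X$ is \emph{adapted} to a collection of rational polytopes if its fan refines their normal fans. Each of these polytopes $G$ then defines a semiample $\Q$-divisor $\sum_\rho h_G(\rho)D_\rho$, again written $G$. It is big if and only if $G$ is full-dimensional. Intersection numbers of such divisors are mixed volumes.

A family of polytopes $(\Delta_i)$ is \emph{independent} if $\dim\Delta_I\ge\#I$ for all $I$, and \emph{irreducible} if $\dim\Delta_I\ge\#I+1$ for all nonempty $I$. A family of $n$ polytopes has positive mixed volume if and only if it is independent.

Let $f_1,\dots,f_r$ have Newton polytopes $\Delta_1,\dots,\Delta_r$, and let $H_i\in|\Delta_i|$ be their divisors on an adapted $X$. If the system is nondegenerate, then $Y=\bigcap H_i$ is smooth and transversal to all torus orbits \cite{Kh1}. For general $f_i$, the divisor $\sum H_i+\sum D_\rho$ has simple normal crossings. Moreover $Y$ is then nonempty if and only if the family is independent, and $Y$ is irreducible if the family is irreducible \cite{Kh2}.

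Let $M'\subset M$ be a saturated sublattice of rank $b$, let $d=n-b$, and denote images in $M''=M/M'$ by double primes. For polytopes $A_j\subset M'_\R$ one has the product formula
\begin{equation}\label{product}
G_1\cdots G_d\,A_1\cdots A_b=(G_1''\cdots G_d'')(A_1\cdots A_b).
\end{equation}
If $b\ge1$, rational polytopes $G_0,\dots,G_d$ have a \emph{mixed fiber polytope} $\Sigma(G_0,\dots,G_d)$; see \cite{McMullen,EK}. It is a rational polytope in $M'_\R$, which we normalize so that
\begin{equation}\label{fiberpolytope}
G_0\cdots G_d\,A_1\cdots A_{b-1}=\Sigma(G_0,\dots,G_d)\,A_1\cdots A_{b-1}
\end{equation}
for all polytopes $A_j\subset M'_\R$.

\begin{lem}\label{duality}
Let $G,G'$ be rational polytopes in a lattice of rank $b\ge1$.
\begin{enumerate}
\item[(a)] We have $G\preceq G'$ if and only if $GA^{b-1}\le G'A^{b-1}$ for all very ample $A$ on all sufficiently fine adapted toric varieties.
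\item[(b)] If $GA_1\cdots A_{b-1}\in\Z$ for all very ample $A_j$ on one adapted toric variety, then $G$ is a translate of a lattice polytope.
\end{enumerate}
In particular, $\Sigma$ is monotone for $\preceq$ and takes lattice polytopes to lattice polytopes, up to translation.
\end{lem}

\begin{proof}
For (a), write $G'$ as an intersection of half-spaces with distinct unit normals $\rho_j$ of rational direction. By Farkas' lemma, $G\preceq G'$ if and only if $\sum c_jh_G(\rho_j)\le\sum c_jh_{G'}(\rho_j)$ for all relations $\sum c_j\rho_j=0$ with $c_j\ge0$. By continuity we may take all $c_j>0$. By Minkowski's existence theorem the two sums are then $GA^{b-1}$ and $G'A^{b-1}$, for a polytope $A$ with facet normals $\rho_j$. On any fine enough toric variety, $A$ is a limit of ample $\Q$-divisors.

For (b), products of very ample classes generate the integral cohomology, so the class of $G$ is integral by Poincar\'e duality.
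\end{proof}

\section{Moduli of nondegenerate complete intersections}\label{secmoduli}

Let $\Delta=(\Delta_1,\dots,\Delta_{n-1})$ be a family of lattice polytopes. The nondegenerate systems with these Newton polytopes form an irreducible variety, over which the curves $Y$ form a smooth projective family. Suppose that $\Delta$ is irreducible. We write $C$ for the general member and $g$ for its genus. If $g\ge2$, we write $\calM_\Delta$ for the closure of the image of the family in $\calM_g$.

A saturated sublattice $M_0\neq0$ contains translates of at most $\rk M_0-1$ of the $\Delta_i$. We call it \emph{tight} if equality holds. The corresponding equations then define a curve $C_0$ in $\T_{M_0}$, and there is a map $C\to C_0$ of smooth projective curves. Its degree is the mixed volume of the images of the other polytopes in $M/M_0$. We call $\Delta$ \emph{minimal} if it is irreducible and this degree is at least $2$ for every tight $M_0\neq M$.

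\begin{lem}\label{minimal}
For $g\ge2$, the locus $\Mci$ lies in the union of the $\calM_\Delta$ with $\Delta$ minimal.
\end{lem}

\begin{proof}
We show by induction on $n$ that the curves of genus $g$ arising from any one family $\Delta$ lie in a finite union of such loci. As that union is closed, it suffices to treat a general system. We may assume that $\Delta$ is independent.

Suppose that $\dim\Delta_I=\#I$ for some $I\ne\emptyset$. After a monomial change of coordinates, the equations in $I$ involve only $\#I$ variables and have finitely many solutions. Substituting a solution in the other equations gives general polynomials with prescribed supports. These form a nondegenerate system in fewer variables. If instead $\Delta$ is irreducible but not minimal, replace $C$ by the isomorphic curve $C_0$.
\end{proof}

Let $\Delta$ be irreducible, and let $\partial C$ be the set of points of $C$ outside the torus. Each $p\in\partial C$ lies on a single toric divisor $D_{\rho_p}$, and $\operatorname{ord}_px^m=\langle m,\rho_p\rangle$. Put
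\[ \deg G=\sum_{p\in\partial C}h_G(\rho_p). \]
This is monotone, translation invariant and additive for Minkowski sums. For a rational polytope it equals $G\Delta_1\cdots\Delta_{n-1}$. For $m\in M\setminus\{0\}$, the number $\deg[0,m]=\frac12\sum_p|\langle m,\rho_p\rangle|$ is the degree of the function $x^m$, and it is positive because $\Delta$ is irreducible. The adjunction formula reads
\begin{equation}\label{adjunction}
2g-2=\sum_i\deg\Delta_i-\#\partial C.
\end{equation}

\section{Adjoint polytopes and their length}\label{secdata}

For $n=2$, the canonical class of $C$ is described by the convex hull of the interior lattice points of the Newton polygon. In higher dimension this role is played by the Fine interior; see Batyrev \cite{Batyrev}. We need a version of it that is stable under slicing.

\begin{defn}
Let $0<\eps\le1$. An \emph{$\eps$-datum} $\calD=(\Delta_1,\dots,\Delta_r;P,F)$ in $M$ consists of lattice polytopes $\Delta_i$, a full-dimensional rational polytope $P$, and a nonempty rational polytope $F$, with the following properties. Put $Q=P+\sum\Delta_i$ and $a=h_Q-h_F$.
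\begin{enumerate}
\item[(D1)] We have $a(\rho)\ge\eps$ for all $\rho\in N\setminus\{0\}$.
\item[(D2)] The polytope $F$ is an intersection of finitely many half-spaces $\langle u,\rho\rangle\ge-h_F(\rho)$ with $\rho\in N$ primitive and $a(\rho)\le1$.
\end{enumerate}
The datum is \emph{irreducible} if $(\Delta_i)$ is. Its \emph{dimension} is then $\delta=n-r$, and its \emph{volume} is $\vol\calD=P^\delta\Delta_1\cdots\Delta_r$.
\end{defn}

An irreducible datum of dimension $0$ has $M=0$ and volume $1$.

\begin{exm}\label{construct}
Let $X$ be adapted to $P$ and the $\Delta_i$. Choose rational numbers $a_\rho\in[\eps,1]$ for its rays, and suppose that
\[ F=\{u:\langle u,\rho\rangle+h_Q(\rho)\ge a_\rho\text{ for all rays }\rho\} \]
is nonempty. Then we obtain an $\eps$-datum. Indeed, (D1) holds because each lattice vector is a nonnegative integral combination of the rays of a cone, on which $h_Q$ is linear. For (D2), discard the inequalities that are strict on all of $F$. Conversely, every $\eps$-datum arises in this way for fine enough $X$, with $a_\rho=\min(1,a(\rho))$. If all $a_\rho=1$, then $F$ is the \emph{Fine interior} of $Q$.
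\end{exm}

We measure $F$ by the zonotopes it contains, using a fractional variant of the Minkowski length of \cite{SS}. For the sake of Section~\ref{secupper} we allow extra real coordinates.

A \emph{lifting} of $\calD$ consists of a finite-dimensional real vector space $W$ and compact convex sets $\widetilde P,\widetilde\Delta_i\subset M_\R\times W$ that project onto $P,\Delta_i$. Put
\[ \widetilde F=\Bigl(\widetilde P+\sum\widetilde\Delta_i\Bigr)\cap(F\times W). \]
The length of the lifting is the supremum of $\sum t_j$ over all inclusions
\[ \sum_jt_j[0,m_j]\preceq\widetilde F,\qquad t_j\ge0,\quad m_j\in(M\setminus\{0\})\times W. \]
The \emph{length} $\ell(\calD)$ is the infimum of the lengths of all liftings. The trivial lifting $W=0$ has $\widetilde F=F$.

\begin{thm}\label{main}
For all $\delta,\eps,q$ there is a number $\nu(\delta,\eps,q)$ such that every irreducible $\eps$-datum of dimension $\delta$ and length at most $q$ has volume at most $\nu(\delta,\eps,q)$.
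\end{thm}

The point is that $\nu$ depends neither on $n$ nor on $r$.

\section{Minimal models}\label{secmodels}

We use the following results. Suppose that $\pi:V\to Z$ is a contraction, $B$ is a $\Q$-divisor on $V$, and $S$ is a prime divisor on a birational model of $Z$. Then $\lct_S$ denotes the largest $t$ for which $B+t\pi^*S$ is sub-lc over the generic point of $S$, computed on a crepant model of $(V,B)$.

\begin{thm}[Birkar]\label{birkar}
For $e\ge1$ and $\eps>0$ there are $v_0,\alpha,\eps'>0$ with the following properties. Let $(V,B)$ be a projective $\Q$-factorial $\eps$-lc pair, with $B$ a big $\Q$-boundary.
\begin{enumerate}
\item[(a)] Suppose that $\dim V=e$ and $K_V+B\sim_\Q0$. Then $\vol(B)\le v_0$, and $(V,B+\alpha\Xi)$ is klt for every $\Q$-divisor $\Xi\ge0$ such that $B-\Xi$ is pseudo-effective.
\item[(b)] Suppose that $V\to Z$ is a contraction of relative dimension $e$, and that $K_V+B\sim_\Q0$ over $Z$. Then $\lct_S\ge\eps'$ for every prime divisor $S$ over $Z$.
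\end{enumerate}
\end{thm}

Part (a) follows from \cite[Corollary 1.2 and Theorem 1.8]{B1}: the varieties $V$ form a bounded family, and $(e+1)A-B$ is pseudo-effective for any very ample $A$. Part (b) is \cite[Theorem 1.1]{B2}.

\begin{thm}[{Kawamata, Ambro \cite[Theorem 0.1]{Ambro}}]\label{ambro}
Let $\pi:V\to Z$ be a contraction from a smooth projective variety onto a smooth curve. Let $B$ be a $\Q$-divisor that is sub-klt over the generic point of $Z$, with $\rk\pi_*\calO_V(\lceil-B\rceil)=1$ and $K_V+B\sim_\Q\pi^*D$. Then
\[ \deg D\ge\deg K_Z+\sum_{z\in Z}(1-\lct_z). \]
\end{thm}

Now let $\calD$ be an $\eps$-datum with $\eps\le1/2$, not necessarily irreducible. Let $X$ be adapted to its polytopes, with the vectors of (D2) among its rays. Take $f_i$ such that $\sum H_i+\sum D_\rho$ has simple normal crossings, and assume that $Y=\bigcap H_i$ is nonempty and irreducible. Put $\Theta=\sum(1-a(\rho))D_\rho$, so that
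\[ K_X+\Theta+P+\sum H_i\sim_\Q F. \]
Let $R$ be $1/j$ times a general member of $|jP|$, with $j$ large and divisible. Let $X_F$ be the projective toric variety of $F$. The divisor $\Theta$ need not be effective, but we can correct this birationally.

\begin{lem}\label{model}
The sub-pair $(Y,(\Theta+R)|_Y)$ is crepant birational to a projective $\Q$-factorial $\eps$-lc pair $(V,B)$ such that $V\to X_F$ is a morphism, $K_V+B\sim_\Q0$ over $X_F$, and $B\ge R_V$. Here $R_V$ is the transform of $R|_Y$.
\end{lem}

\begin{proof}
Let $\Theta^+$ be the positive part of $\Theta$. The pair $(X,\Theta^++R+\sum H_i)$ is dlt. By (D2), its log canonical divisor is $\Q$-linearly equivalent to a toric divisor whose polytope of sections is $F\ne\emptyset$. Run the toric minimal model program for this divisor \cite{FS}. It preserves the polytope of sections and the dlt property, and it ends with a toric variety $X_1$ on which the divisor is nef.

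On $X_1$ the divisor is therefore the nef divisor defined by $F$. So $X_1\to X_F$ is a morphism, the negative part of $\Theta$ has been contracted, and the resulting dlt pair is crepant birational to $(X,\Theta+R+\sum H_i)$.

The map $X\dashrightarrow X_1$ is an isomorphism on the torus, so the transform of $Y$ is an lc center of this dlt pair. Adjunction \cite[Section 4.2]{Kollar} endows it with an effective boundary, crepant birational to $(\Theta+R)|_Y$. The latter has simple normal crossings and coefficients at most $1-\eps$, so we have an $\eps$-lc pair. Let $(V,B)$ be a small $\Q$-factorialization. The components of $R_V$ have coefficient $1/j$ in the effective divisor $B$, so $B\ge R_V$.
\end{proof}

Since $R$ is general, $R_V$ is the push-forward of a nef and big divisor from a common resolution of $Y$ and $V$. In particular $B$ is big.

\begin{cor}\label{fiberbound}
Suppose in addition that $F$ is a point and $\dim Y=e\ge1$. Then $(P|_Y)^e\le v_0$, and $(Y,\Theta|_Y+\alpha\Xi)$ is sub-klt for every effective $\Xi\sim_\Q P|_Y$. Here $v_0$ and $\alpha\in\Q\cap(0,1]$ depend only on $e$ and $\eps$.
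\end{cor}

\begin{proof}
We apply Theorem~\ref{birkar}(a), decreasing $\alpha$ if necessary. First, $(P|_Y)^e\le\vol(R_V)\le\vol(B)$. Next, pull $\Xi$ back to a common resolution and push it down to a divisor $\Xi_V\sim_\Q R_V$ on $V$. The pair $(V,B+\alpha\Xi_V)$ is klt, hence so is $(V,B+\alpha(\Xi_V-R_V))$. As $\Xi-R|_Y$ is $\Q$-principal, this pair is crepant birational to $(Y,(\Theta+(1-\alpha)R)|_Y+\alpha\Xi)$.
\end{proof}

\section{Slicing}\label{secslice}

Let $\calD$ be an irreducible $\eps$-datum of dimension $\delta$, and suppose that $F$ is not full-dimensional. Translating $P$ and $F$, we assume that $0\in F$. Let $M'\subset M$ be the saturated sublattice spanned by $F$, and use the notation $b$, $d$, $M''$ of Section~\ref{secsystems}.

Number the polytopes so that $\Delta_{s+1},\dots,\Delta_r$ are the ones having a translate in $M'_\R$. Translating them, and compensating in $P$, we assume that they lie in $M'_\R$. Define
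\begin{gather*}
P'=(P+\Delta_1+\dots+\Delta_s)\cap M'_\R,\qquad \calD'=(\Delta_{s+1},\dots,\Delta_r;P',F),\\
e=d-s,\qquad v=(P'')^e\Delta_1''\cdots\Delta_s''.
\end{gather*}
We call $\calD'$ the \emph{slice} of $\calD$ and $e$ its \emph{drop}.

\begin{prop}\label{slice}
We have $e\ge0$. There are $\gamma\ge1$ and $\eps'>0$, depending only on $e$ and $\eps$, for which the following hold.
\begin{enumerate}
\item[(i)] We have $0<v\le\gamma$.
\item[(ii)] The slice $\calD'$ is an irreducible $\eps'$-datum of dimension $\delta-e$, and $\ell(\calD')\le\ell(\calD)$.
\item[(iii)] If $b\ge1$, then $\Sigma(\Delta_1,\dots,\Delta_s,P,\dots,P)\preceq\gamma vP'$, where $P$ occurs $e+1$ times.
\item[(iv)] We have $\vol\calD\le\gamma^{\delta+1}\vol\calD'$.
\end{enumerate}
If $e=0$, then $v=1$, and one can take $\gamma=1$ and $\eps'=\eps$.
\end{prop}

The last assertion is essential, since we will have no bound on the number of slices with drop $0$.

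\begin{proof}
Choose a toric morphism $\pi:X\to X'$ extending $\T_M\to\T_{M'}$, with $X$ as in Section~\ref{secmodels} and $X'$ adapted to the polytopes in $M'_\R$. We may take $X'$ as fine as we like. Let $Y=H_1\cap\dots\cap H_s$ for general $f_i$; it is irreducible. Put
\begin{gather*}
h=h_{P+\Delta_1+\dots+\Delta_s},\qquad h'=h_{P'},\\
\Theta_0=\sum(1-h(\rho))D_\rho,\qquad\Theta_0'=\sum(1-h'(\rho'))D_{\rho'}.
\end{gather*}
Omitting restrictions to $Y$ from the notation, we have
\begin{equation}\label{trivial}
K_Y+\Theta_0+P\sim_\Q0,\qquad K_{X'}+\Theta_0'+P'\sim_\Q0.
\end{equation}

\emph{Step 1: the fibers.} Let $N''\subset N$ be the annihilator of $M'$. On $N''$ we have $h=a$. The inequalities in (D2) that are equalities on all of $F$ have normals that positively span $N''_\R$. Hence $\calD''=(\Delta_1'',\dots,\Delta_s'';P'',\{0\})$ is an $\eps$-datum. An interior lattice point $m$ of $Q''$ satisfies $\langle m,\rho\rangle>-1$ for each of these normals $\rho$, so $m=0$. Thus $0$ is the only interior lattice point of $Q''$. If one of the summands $\Delta_i''$ with $i\le s$ is omitted, there is no interior lattice point at all, because adding $\Delta_i''$ back would produce two.

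For $I\subset\{1,\dots,s\}$ put $L_I=K_X+\lceil P\rceil+\Delta_I$. For the full set, $L_I=\lceil-\Theta_0\rceil$. By Kawamata--Viehweg vanishing, $R^j\pi_*\calO_X(L_I)=0$ for $j>0$. The torsion-free sheaf $\pi_*\calO_X(L_I)$ is free over $\T_{M'}$, with a basis indexed by the interior lattice points of $P''+\Delta_I''$. So it vanishes unless $I$ is the full set. The Koszul complex of $f_1,\dots,f_s$ therefore shows that restriction is an isomorphism
\begin{equation}\label{koszul}
\pi_*\calO_X(\lceil-\Theta_0\rceil)\xrightarrow{\ \sim\ }\pi_*\calO_Y(\lceil-\Theta_0\rceil).
\end{equation}
Over $\T_{M'}$ both sheaves are freely generated by the function $1$, and $\lceil-\Theta_0\rceil$ is effective there. It follows that $Y\to X'$ is surjective with connected fibers. In particular $e\ge0$, and a general fiber $\Phi$ is irreducible of dimension $e$, with $v=(P|_\Phi)^e>0$.

If $e=0$, then $Y\to X'$ is birational and $v=1$; in this case set $\alpha=v_0=1$. If $e\ge1$, apply Corollary~\ref{fiberbound} to $\calD''$ and $\Phi$ to obtain $\alpha$ and $v_0$. Put $\gamma=\max(v_0,(e+1)/\alpha)$. This gives (i).

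\emph{Step 2: divisors on the base.} We claim that for every prime divisor $S\subset X'$ there is a prime divisor $E\subset Y$ dominating $S$, of multiplicity $\kappa$ in $\pi^*S$, such that
\begin{equation}\label{disc}
1-\operatorname{coeff}_E\Theta_0\le\kappa\,(1-\operatorname{coeff}_S\Theta_0').
\end{equation}
Suppose that $S$ meets the torus and that there is no such $E$. Then $\lceil-\Theta_0\rceil\ge\pi^*S$ on $Y$ over the generic point of $S$. The inverse of a local equation of $S$ is then a section of the sheaf \eqref{koszul} at that point, a contradiction.

Suppose that $S=D_{\rho'}$. We show more precisely that $E$ can be taken to be a component of $D_\rho\cap Y$, where
\begin{equation}\label{ray}
\rho|_{M'}=\kappa\rho',\qquad h(\rho)=\kappa h'(\rho').
\end{equation}
Translating $P$ by a vector of $M'_\Q$ affects neither \eqref{ray} nor the proof of \eqref{koszul}, so for this purpose we may assume that $h'(\rho')=0$. By linear programming duality, $h'(\rho')$ is the minimum of $h$ on the vectors of $N_\R$ restricting to $\rho'$. Write a minimizer as a positive combination of the rays of a cone. These rays restrict to nonnegative multiples of $\rho'$, so $h\ge0$ on them, and hence $h=0$ on them. As $h>0$ on $N''\setminus\{0\}$, they restrict to positive multiples of $\rho'$.

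Thus $1$ is not a section of the left side of \eqref{koszul} at the generic point of $S$, and so it is not a section of the right side. This means that some component $E$ of some $D_\rho\cap Y$ with $h(\rho)\le0$ meets the fiber over that point. Such a $\rho$ satisfies \eqref{ray}. By transversality, $\kappa$ is the multiplicity of $E$ in $\pi^*S$.

\emph{Step 3: proof of} (ii). The polytope $P'$ is full-dimensional because $0$ is interior to $Q''$. The sum $Q'=P'+\sum_{i>s}\Delta_i$ equals $Q\cap M'_\R$. Put $a'=h_{Q'}-h_F$. Then $a'(\rho|_{M'})\le a(\rho)$, so restricting the inequalities of (D2) to $M'_\R$ proves (D2) for $\calD'$.

For (D1), let $\rho'$ be primitive, choose $X'$ having $\rho'$ as a ray, and take $\rho$ and $E$ as in \eqref{ray}. The difference $a-h$ is the pull-back of $a'-h'$, so $a(\rho)=\kappa a'(\rho')$. If $e=0$, then $\kappa=1$ by birationality, and $a'(\rho')\ge\eps$. If $e\ge1$, apply Lemma~\ref{model} to the datum $(\Delta_1,\dots,\Delta_s;P+\sum_{i>s}\Delta_i,F)$. By Step 1, the resulting morphism $V\to X_F$ is a contraction of relative dimension $e$. The divisor $E$ has log discrepancy $a(\rho)$ with respect to $(V,B)$. Theorem~\ref{birkar}(b) gives
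\[ \eps'\le\lct_{D_{\rho'}}\le a(\rho)/\kappa=a'(\rho'). \]

Finally, a lifting of $\calD$ induces a lifting of $\calD'$: take for $\widetilde P'$ the part of $\widetilde P+\sum_{i\le s}\widetilde\Delta_i$ lying over $M'_\R$. The two liftings have the same $\widetilde F$, so $\ell(\calD')\le\ell(\calD)$.

\emph{Step 4: proof of} (iii). The use of a log canonical threshold on the fibers to bound a volume follows Jiang \cite{Jiang}. Let $A$ be very ample on $X'$, and let $Z\subset X'$ be the intersection of $b-1$ general members of $|A|$. Its preimage $Y_Z\subset Y$ is smooth and irreducible of dimension $e+1$. Write $\Sigma$ for the polytope in (iii). By \eqref{fiberpolytope}, $\Sigma\cdot Z=(P|_{Y_Z})^{e+1}$.

Fix a point $z_0\in Z$ and a rational number $\lambda$ with $0\le\lambda<\Sigma\cdot Z/((e+1)v)$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, there is an effective $\Xi\sim_\Q P-\lambda\pi^*z_0$ on $Y_Z$. With $R\sim_\Q P$ general as before, consider on $Y_Z$ the divisor
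\[ B=\Theta_0+\alpha\Xi+(1-\alpha)R. \]
By the choice of $\alpha$, it is sub-klt over the generic point of $Z$. There we have $0\le\lceil-B\rceil\le\lceil-\Theta_0\rceil$, so the rank condition of Theorem~\ref{ambro} follows from \eqref{koszul}. By \eqref{trivial},
\[ K_{Y_Z}+B\sim_\Q\pi^*\bigl((b-1)A|_Z-\alpha\lambda z_0\bigr). \]
Since $Z$ is general and $B\ge\Theta_0$, inequality \eqref{disc} gives $\sum_z(1-\lct_z)\ge\Theta_0'\cdot Z$. Theorem~\ref{ambro} now yields
\[ (b-1)A\cdot Z-\alpha\lambda\ge\bigl(K_{X'}+(b-1)A+\Theta_0'\bigr)\cdot Z. \]
By \eqref{trivial} this says that $\alpha\lambda\le P'\cdot Z$. Letting $\lambda$ increase, we get $\Sigma A^{b-1}\le\gamma vP'A^{b-1}$. Lemma~\ref{duality}(a) gives (iii).

\emph{Step 5: proof of} (iv). Put $\delta'=\delta-e$ and
\[ s_j=P^{e+j}(P')^{\delta'-j}\Delta_1\cdots\Delta_r\qquad(0\le j\le\delta'). \]
By \eqref{product}, $s_0=v\vol\calD'>0$. All $s_j$ are then positive, because a small multiple of $P'$ fits in $P$. If $\delta'\ge1$, then \eqref{fiberpolytope} and (iii) give $s_1\le\gamma s_0$. By the Alexandrov--Fenchel inequality the sequence $(s_j)$ is log-concave. Hence $\vol\calD=s_{\delta'}\le\gamma^{\delta'}v\vol\calD'$.
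\end{proof}

\section{Shrinking: a bound in terms of the length}\label{secshrink}

To prove Theorem~\ref{main}, we shrink $P$. If this succeeds, the length decreases by an amount that depends on the size of $P$. If it fails, we can slice. The following notion records the size of $P$.

\begin{defn}
Let $c>0$ and $j\in\{1,2\}$. An irreducible datum is \emph{$(c,j)$-wide} if there is a lattice polytope $\Lambda$ with $c\Lambda\preceq P$, such that the $\Delta_i$ together with $j$ copies of $\Lambda$ are independent.
\end{defn}

For $j=1$, this just says that $c\sigma\preceq P$ for some lattice segment $\sigma$. A $(c,2)$-wide datum is $(c,1)$-wide.

\begin{lem}\label{wide}
There is an absolute constant $c_0\in(0,1]$ such that the following hold in the situation of Proposition~\ref{slice}.
\begin{enumerate}
\item[(a)] If $e=0$ and $\calD$ is $(c,j)$-wide, then $\calD'$ is $(c,j)$-wide.
\item[(b)] If $e=1$, $\eps=1/2$, and $\calD$ is $(1/2,2)$-wide, then $\calD'$ is $(c_0,1)$-wide.
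\end{enumerate}
\end{lem}

\begin{proof}
In both cases $\delta-e\ge1$, so $b\ge1$.

For (a), let $\Lambda'=\Sigma(\Delta_1,\dots,\Delta_s,\Lambda)$. By Lemma~\ref{duality} and Proposition~\ref{slice}(iii), this is a lattice polytope with $c\Lambda'\preceq P'$. We compute intersection numbers on the irreducible $\delta$-fold defined by all $r$ equations. By \eqref{product}, the class $P'$ is nef and big on it, and it suffices to show that $(\Lambda')^j(P')^{\delta-j}>0$. By hypothesis $\Lambda^jP^{\delta-j}>0$, and hence $\Lambda^j(P')^{\delta-j}>0$.

By \eqref{fiberpolytope}, $\Lambda'(P')^{\delta-1}=\Lambda(P')^{\delta-1}>0$, which settles $j=1$. For $j=2$, consider the form $(G,G')=GG'(P')^{\delta-2}$. We have $(\Lambda,\Lambda)>0$, and $(\Lambda,\Lambda')=(\Lambda',\Lambda')$ by \eqref{fiberpolytope}. If the latter number were zero, the Hodge index theorem would put $\Lambda'$ in the kernel of the form. This contradicts $(\Lambda',P')>0$.

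For (b), the constant $\gamma$ is absolute, and we take $c_0=1/(4\gamma^2)$. Recall that the fiber $\Phi$ is a curve. If $\Lambda\cdot\Phi>0$, put $G=\Lambda$ and $\Lambda'=\Sigma(\Delta_1,\dots,\Delta_s,\Lambda,\Lambda)$. This is a lattice polytope, and $\frac14\Lambda'\preceq\gamma vP'\preceq\gamma^2P'$.

If $\Lambda\cdot\Phi=0$, put $G=P$ and $\Lambda'=v^{-1}\Sigma(\Delta_1,\dots,\Delta_s,P,\Lambda)$, so that $\frac12\Lambda'\preceq\gamma P'$. Let $Z\subset X'$ be a general complete intersection curve of very ample divisors. On $Y_Z$, the line bundle $\Lambda$ is globally generated and has degree $0$ on the fibers. It is therefore the pull-back of a line bundle on $Z$, whose degree is $\Lambda'\cdot Z$. By Lemma~\ref{duality}(b), $\Lambda'$ is again a translate of a lattice polytope.

It remains to see that $\Lambda'$ is not a point. In both cases the family $\Delta_1,\dots,\Delta_s,G,\Lambda$ is independent in $M$, and $\Delta_1'',\dots,\Delta_s'',G''$ is independent in $M''$. So any $i$ members of the first family, together with $P'$, have a sum of dimension at least $b+i-1$. The first family thus stays independent when we add $b-1$ copies of $P'$. By \eqref{fiberpolytope}, $\Lambda'(P')^{b-1}>0$.
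\end{proof}

\begin{prop}\label{shrink}
Let $\calD$ be an irreducible $\eps$-datum of dimension $\delta\ge1$. There is an irreducible $\eps$-datum $\calD^*$ of dimension $\delta$ with
\[ \vol\calD\le2^\delta\vol\calD^*,\qquad\ell(\calD^*)\le\ell(\calD), \]
which is $(c/2,j)$-wide whenever $\calD$ is $(c,j)$-wide, and which satisfies one of the following.
\begin{enumerate}
\item[(A)] Its polytope $F^*$ is not full-dimensional, and its drop is at least $1$.
\item[(B)] It is a $1/2$-datum, and $\ell(\calD^*)\le\ell(\calD)-c/2$ whenever $\calD$ is $(c,1)$-wide.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\calD$ as in Example~\ref{construct}. For rational $t\in(0,1]$, replace $P$ by $tP$ and $a_\rho$ by $1-t+ta_\rho$, and let $F_t$ be the resulting polytope. If $F_t\ne\emptyset$, we get a $(1-t+t\eps)$-datum $\calD_t$, of volume $t^\delta\vol\calD$.

We have $F_t+(1-t)P\subset F$. A lifting of $\calD$ gives the lifting $t\widetilde P,\widetilde\Delta_i$ of $\calD_t$, and $\widetilde F_t+(1-t)\widetilde P\subset\widetilde F$. Every segment in $P$ lifts to a segment in $\widetilde P$. So if $\calD$ is $(c,j)$-wide, then $\calD_t$ is $(tc,j)$-wide and
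\begin{equation}\label{gain}
\ell(\calD_t)\le\ell(\calD)-(1-t)c.
\end{equation}
The condition $F_t\ne\emptyset$ is given by finitely many rational linear inequalities in $t$. As long as $F_t$ is full-dimensional, $t$ can be decreased further.

We now alternate two operations, and write $T$ for the product of all factors $t$ used so far. If the current $F$ is full-dimensional, we shrink until either $T=1/2$, in which case we stop, or $F$ ceases to be full-dimensional. If the current $F$ is not full-dimensional, we stop if the drop is positive, and otherwise pass to the slice. Each slice lowers the rank of the lattice, so the process ends with some datum $\calD^*$.

By Proposition~\ref{slice} and Lemma~\ref{wide}(a), a slice with drop $0$ preserves $\delta$, $\eps$ and wideness. It does not decrease the volume or increase the length. So at every stage we have a $(1-T+T\eps)$-datum of volume at least $T^\delta\vol\calD$. If $\calD$ is $(c,j)$-wide, this datum is $(Tc,j)$-wide, and by \eqref{gain} its length is at most $\ell(\calD)-(1-T)c$. Stopping at $T=1/2$ gives (B), and stopping earlier gives (A).
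\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The theorem is vacuous for $q<0$. We assume it for $q-c_0/2$, for all $\delta$ and $\eps$, and prove it for $q$ by induction on $\delta$. The case $\delta=0$ is trivial. Below, ``bounded'' means bounded in terms of $\delta$, $\eps$ and $q$. Let $\calD$ be an irreducible $\eps$-datum of dimension $\delta\ge1$ and length at most $q$.

First suppose that $\calD$ is $(c_0,1)$-wide, and apply Proposition~\ref{shrink}. In case (A), the slice of $\calD^*$ has smaller dimension, so its volume is bounded by induction on $\delta$. Proposition~\ref{slice}(iv) then bounds $\vol\calD$. In case (B), we have $\ell(\calD^*)\le q-c_0/2$, and the volume is again bounded. This settles the $(c_0,1)$-wide case in dimension $\delta$, for every $\eps$.

For general $\calD$, apply Proposition~\ref{shrink} as well. Case (A) is treated as before, so we may assume that $\eps=1/2$.

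Suppose that $r=0$. If $P$ contains a translate of a lattice segment, we are in the wide case. If not, then $P^\delta\le\delta!$ by Blichfeldt's theorem.

Suppose that $r\ge1$. We give up one equation and form
\[ \calD^+=(\Delta_1,\dots,\Delta_{r-1};P+\Delta_r,F). \]
This is an irreducible $1/2$-datum of dimension $\delta+1$, with $\vol\calD\le\vol\calD^+$ and $\ell(\calD^+)\le\ell(\calD)$. Since $\Delta_1,\dots,\Delta_r$ is irreducible, $\calD^+$ is $(1,2)$-wide with $\Lambda=\Delta_r$. Apply Proposition~\ref{shrink} to $\calD^+$. There are three outcomes.
\begin{itemize}
\item In case (B), the new length is at most $q-1/2\le q-c_0/2$.
\item In case (A) with drop at least $2$, the slice has dimension at most $\delta-1$.
\item In case (A) with drop $1$, the slice has dimension $\delta$, and it is $(c_0,1)$-wide by Lemma~\ref{wide}(b).
\end{itemize}
In each case the last datum has bounded volume. By Propositions~\ref{slice} and~\ref{shrink}, so does $\calD$.
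\end{proof}

\section{Gonality of nondegenerate complete intersections}\label{secgon}

\begin{prop}\label{monomial}
Let $\Delta$ be minimal of genus $g\ge2$, and let $q>0$. Then some nonconstant monomial has degree at most $\max(2g/q,\nu(2,1,q))$ on $C$.
\end{prop}

\begin{proof}
Since $g\ge2$, we have $n\ge2$. Let $A$ be a lattice polytope with $0$ in its interior. For rational $t>0$, let $F_t$ be the Fine interior of $tA+\sum\Delta_i$. It increases with $t$ and is nonempty for large $t$.

We claim that it is nonempty for all $t>0$. Otherwise there is a least $t>0$ with $F_t\neq\emptyset$, and this $F_t$ is not full-dimensional. The datum $(\Delta_1,\dots,\Delta_{n-1};tA,F_t)$ has dimension $1$, so its drop is $0$ or $1$. If the drop is $0$, then $M'\ne M$ is tight and $C\to C_0$ has degree $v=1$, contradicting minimality. If the drop is $1$, then $M'=0$. Lemma~\ref{model} then gives a nonzero effective divisor $B\sim_\Q-K_C$, contradicting $g\ge2$.

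Take $t$ so small that $t\deg A\le2$, and consider the irreducible $1$-datum
\[ \calD=(\Delta_2,\dots,\Delta_{n-1};\Delta_1+tA,F_t) \]
of dimension $2$. By (D1) and \eqref{adjunction}, $\deg F_t\le2g$. Suppose that every lattice segment has degree at least $2g/q$. Then the trivial lifting shows that $\ell(\calD)\le q$. By Theorem~\ref{main},
\[ \deg\Delta_1=\Delta_1^2\Delta_2\cdots\Delta_{n-1}\le\vol\calD\le\nu(2,1,q). \]
Any edge of $\Delta_1$ then gives the required monomial.
\end{proof}

Gonality does not increase under specialization. So Lemma~\ref{minimal} and Proposition~\ref{monomial}, with $q=2/\eta$, prove the first theorem of the introduction.

\begin{exm}\label{quadrics}
A general intersection of $n-1$ quadrics in $\PP^n$ has genus $g=1+(n-3)2^{n-2}$. By a theorem of Lazarsfeld (see \cite{HLU}), its gonality is at least $2^{n-2}$, which is of order $g/\log g$. So, in contrast with the case $n=2$, there is no bound of the form $O(g^{1-\eta})$.
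\end{exm}

\section{An upper bound for $\dim\Mci$}\label{secupper}

Curves of gonality $k$ depend on at most $2g+2k-5$ moduli, so we already know that $\dim\Mci\le2g+o(g)$. To bound the error term, we apply Theorem~\ref{main} a second time and find a second function of small degree.

We use the following classical dimension counts, for $g\ge3$. The first three come from the Riemann--Hurwitz formula and Riemann's existence theorem. The last is the dimension of a Severi variety; see \cite{HM,Tyomkin}.
\begin{enumerate}
\item[(C1)] Curves with a nontrivial automorphism have at most $2g-1$ moduli.
\item[(C2)] Covers of a given degree $k\ge2$ of curves of positive genus have at most $2g-2$ moduli.
\item[(C3)] Covers of $\PP^1$ of a given degree with $\beta$ branch points have at most $\beta-3$ moduli.
\item[(C4)] Curves birational to a curve of bidegree $(k,l)$ in $\PP^1\times\PP^1$ have at most $g-1+2k+2l$ moduli.
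\end{enumerate}

Let $\Delta$ be minimal, and let $M_0$ be maximal among the tight sublattices different from $M$. Let $\varphi:C\to C_0$ be the corresponding map and $k\ge2$ its degree. Let $\Delta_1,\dots,\Delta_s$ be the polytopes with no translate in $M_0$, and denote images in $\overline M=M/M_0$ by bars. Then $\rk\overline M=s$ and $k=\overline\Delta_1\cdots\overline\Delta_s$. Moreover,
\begin{equation}\label{strict}
\dim\overline\Delta_I\ge\#I+1\qquad\text{for }\emptyset\ne I\subsetneq\{1,\dots,s\}.
\end{equation}
Indeed, $\dim\overline\Delta_I\ge\#I$ by irreducibility, and equality would give a larger proper tight sublattice.

\begin{lem}\label{generate}
Suppose that $C$ has no nontrivial automorphism. Then $\CC(C)=\CC(C_0)(x^m)$ for every $m\in M\setminus M_0$.
\end{lem}

\begin{proof}
Let $M_1$ be the saturation of $M_0+\Z m$. We first show that $C$ maps birationally to its image in $\T_{M_1}$. Let $p\in C$ be a general point, and let $p'\in C\cap\T_M$ have the same image.

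Fix $i\le s$, and let $S\subset\T_M$ be the irreducible surface defined by the equations other than $f_i$. By \eqref{strict}, the polytopes $\Delta_j$ with $j\ne i$, together with two copies of a full-dimensional polytope of $M_1$, are independent. So $S\to\T_{M_1}$ is generically finite onto its image. We may view $p$ as a general point of $S$, and $f_i$ as a general polynomial vanishing at $p$. The fiber of $S\to\T_{M_1}$ through $p$ is finite and contains $p'$. Hence every polynomial supported on $\Delta_i$ that vanishes at $p$ also vanishes at $p'$.

In other words, for $\zeta=p'/p$ the value $\zeta^u$ is the same for all $u\in\Delta_i\cap M$. This also holds for $i>s$, since $\zeta$ is trivial on $M_0$. So multiplication by $\zeta$ preserves $C$, which forces $\zeta=1$.

Thus $\CC(C)=\CC(C_0)(x^{m_1})$, where $m_1$ generates $M_1/M_0$. A power of $x^{m_1}$ lies in $\CC(C_0)(x^m)$. So $\CC(C)$ is a cyclic Galois extension of that field, and the extension must be trivial.
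\end{proof}

\begin{lem}\label{second}
If $k>\nu(1,1,q)$, then there is an $m\in M_\R$ with $\overline m\in\overline M\setminus\{0\}$ and $\deg[0,m]\le(2g+2k)/q$.
\end{lem}

\begin{proof}
We first show that $\sum\overline\Delta_i$ has an interior lattice point. On an adapted toric variety, $H^j(\calO(-\overline\Delta_I))$ vanishes unless $j=\dim\overline\Delta_I$. In that degree, its dimension is the number of lattice points in the relative interior of $\overline\Delta_I$ \cite[Theorem 9.2.7]{CLS}. The Koszul complex of $s$ general equations, which define $k$ points, gives
\[ k-1\le\sum_{I\ne\emptyset}h^{\#I}(\calO(-\overline\Delta_I)). \]
By \eqref{strict} only the full set contributes, and $k\ge2$.

Let $A\subset\overline M_\R$ be a lattice polytope with $0$ in its interior, and let $t>0$ be small and rational. The Fine interior $F$ of $tA+\sum\overline\Delta_i$ is nonempty. So
\[ \calD=(\overline\Delta_2,\dots,\overline\Delta_s;\overline\Delta_1+tA,F) \]
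is an irreducible $1$-datum of dimension $1$ and volume at least $k$. By Theorem~\ref{main}, $\ell(\calD)>q$.

Choose a splitting $M=\overline M\times M_0$. Then $\Delta_2,\dots,\Delta_s$ and $\Delta_1+tA$ form a lifting of $\calD$. It suffices to show that $\deg\widetilde F\le2g+2k$ for this lifting.

Let $\partial_1$ be the set of $p\in\partial C$ with $\rho_p|_{M_0}=0$, and let $\partial_2$ be its complement. Applying (D1) at the points of $\partial_1$, we get
\[ \deg\widetilde F\le t\deg A+\sum_{i\le s}\deg\Delta_i-\#\partial_1. \]
The points of $\partial_2$ lie over $\partial C_0$, so $\#\partial_2\le k\,\#\partial C_0$. By \eqref{adjunction} for $C_0$, we have $\sum_{i>s}\deg\Delta_i\ge k(\#\partial C_0-2)$. Hence \eqref{adjunction} for $C$ gives
\[ \sum_{i\le s}\deg\Delta_i-\#\partial_1\le2g-2+2k. \]
It remains to take $t\deg A\le2$.
\end{proof}

\begin{thm}\label{upper}
There is an absolute constant $k_0$ with the following property. If $\Delta$ is minimal of genus $g\ge2$ and $\dim\calM_\Delta\ge2g$, then every curve in $\calM_\Delta$ has gonality at most $k_0$. Consequently $\dim\Mci\le2g+2k_0-5$.
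\end{thm}

\begin{proof}
Curves of bounded genus have bounded gonality, so we may assume that $g$ is large. By Proposition~\ref{monomial}, some nonconstant monomial has degree at most $g/100$. Every saturated sublattice of rank $1$ is tight, so we can choose $M_0$ as above containing the exponent of this monomial. Then $k\le g/100$.

By (C1) and (C2), the general curve $C$ has no nontrivial automorphism, and $C_0\cong\PP^1$. It therefore suffices to show that $k\le\max(8,\nu(1,1,100))$. Suppose not. Lemma~\ref{second} gives an $m\in M_\R$ with
\[ \lambda:=\deg[0,m]\le(2g+2k)/100. \]
We must round $m$ to an actual function on $C$.

Call $z\in C_0$ \emph{heavy} if its fiber contains fewer than $k/2$ unramified points. Let $r_z=k-\#\varphi^{-1}(z)$. A heavy point has $r_z\ge k/4$, and so $r_z-1\ge k/8$. By (C3), $\varphi$ has at least $2g+3$ branch points, while $\sum r_z=2g-2+2k$. So the sum of $r_z-1$ over the branch points is less than $2k$, and there are at most $16$ heavy points.

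Write $m=m_1+m_0$ with $m_1\in M\setminus M_0$ and $m_0\in(M_0)_\R$. The real divisor $D=\sum_p\langle m,\rho_p\rangle p$ has $\ell^1$-norm $2\lambda$. It has the form
\[ D=\divi(x^{m_1})+\varphi^*\sum_z(n_z+\theta_z)z,\qquad n_z\in\Z,\quad|\theta_z|\le\tfrac12,\quad\sum_z(n_z+\theta_z)=0. \]
At an unramified point over $z$, the coefficient of $D$ has absolute value at least $|\theta_z|$. Treating the heavy points separately, we get
\[ k\sum_z|\theta_z|\le4\lambda+8k. \]
Let $\psi\in\CC(C_0)$ have divisor $\sum n_z(z-\infty)$, and put $y=x^{m_1}\psi$. Then $\divi(y)=D-\varphi^*\sum\theta_z(z-\infty)$, so $y$ has degree at most $5\lambda+8k$.

By Lemma~\ref{generate}, the map $(\varphi,y):C\to\PP^1\times\PP^1$ is birational onto its image. Now (C4) gives
\[ \dim\calM_\Delta\le g-1+18k+10\lambda<1.4\,g, \]
a contradiction. The last assertion follows from Lemma~\ref{minimal} and (C3).
\end{proof}

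\begin{rmk}\label{charp}
Both upper bounds of the introduction hold, with the same constants, over an algebraically closed field of characteristic $p$. Lift a nondegenerate system to the Witt vectors, keeping the supports. The lift is nondegenerate and defines a smooth projective family of curves. So each curve in question is a specialization of a nondegenerate complete intersection in characteristic $0$, and its gonality is no larger. Furthermore, the loci $\calM_\Delta$ are defined over $\Q$, and the fibers of their closures over $\Z$ have dimension at most $\dim\calM_\Delta$.
\end{rmk}

\section{Tetragonal curves and a lower bound for $\dim\Mci$}\label{seclower}

For $n=2$, the bound $2g+1$ is attained by trigonal curves \cite{CV}. With one more variable we reach the tetragonal locus, which completes the proof of the second theorem of the introduction.

\begin{prop}
If $g\ge6$, then $\dim\Mci\ge2g+3$.
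\end{prop}

\begin{proof}
We use the description of covers of degree $4$ by Casnati and Ekedahl \cite{CE}. Such a cover of $\PP^1$ of genus $g$ determines bundles $\mathcal E=\bigoplus_{i=1}^3\calO(e_i)$ and $\mathcal F=\calO(b_1)\oplus\calO(b_2)$, both of degree $g+3$. The curve is the zero scheme in $\PP(\mathcal E)$ of a section of $\operatorname{Sym}^2\mathcal E\otimes\mathcal F^\vee$, so it is a complete intersection of two divisors in a toric threefold.

Take $\mathcal E$ and $\mathcal F$ balanced. For $g\ge6$ we have $2\lfloor(g+3)/3\rfloor\ge\lceil(g+3)/2\rceil$, and both linear systems are base point free and big. A general pair of divisors is therefore nondegenerate, and it defines a smooth connected cover with these bundles. Balancedness is an open condition, so we obtain a dense subset of the Hurwitz space. For $g\ge6$, its image in $\calM_g$ has dimension $2g+3$ \cite{AC}.
\end{proof}

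By Theorem~\ref{upper}, a larger family would have to consist of curves of gonality $k$ with $5\le k\le k_0$, and would have codimension less than $2k-8$ in the $k$-gonal locus. Whether such families exist for large $g$ remains open. The first case to decide is whether the general pentagonal curve is a nondegenerate complete intersection.

\end{document}
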